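\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,bottom=2cm,top=2cm]{geometry}

\DeclareMathOperator{\tr}{tr}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Singularities of Separation Coordinates in Every Dimension\\
and the Topology of St\"ackel Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the singularities of orthogonal separation coordinates for
geodesic flows of smooth Riemannian metrics in every dimension, with no
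nondegeneracy assumption. Near each point the coordinate web is
diffeomorphic to a product of Cartesian, conical and rotational parabolic
webs of Euclidean space. We deduce that a closed Riemannian manifold with a
St\"ackel system is finitely covered by a product of spheres, and that on
the universal cover its web is a product of the classical webs of round
spheres and lines. In particular, a closed simply connected real-analytic
Riemannian manifold whose geodesic flow separates orthogonally near a single
point is diffeomorphic to a product of spheres.
\end{abstract}

\tableofcontents

\section{Introduction}

Orthogonal separation coordinates for a geodesic flow rarely exist on the
whole manifold. Jacobi's coordinates on the ellipsoid break down at the
umbilic points, and spherical coordinates break down along an axis. The
quadratic integrals produced by the separation, which form a \emph{St\"ackel
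system}, remain smooth at such points. This raises a local question and a
global one: how can the coordinates of a St\"ackel system degenerate, and
which closed manifolds carry such a system? We answer the first question, and
the second up to finite coverings, for Riemannian metrics of any dimension.

For surfaces the answers are known. A Riemannian singularity is a polar centre
or a focus, and a closed surface with a St\"ackel system is covered by the
sphere or the torus \cite{Kol,BMF}. Akpan \cite{Akpan}, building on
\cite{AB}, recently classified the singularities on analytic surfaces of any
signature; that paper is our starting point.

In higher dimensions there are results for special classes. Kalnins and Miller
\cite{KM} found all separation coordinates on the round sphere and in
Euclidean space. Kiyohara \cite{Kiy} studied St\"ackel systems, under the name
of Liouville manifolds, assuming that they are \emph{proper}: no nonzero
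element vanishes to second order at a point. He described their local
structure and classified the compact ones of rank one. Properness already
excludes polar coordinates. For the systems that come from geodesically
equivalent metrics, Matveev \cite{Mat} gave normal forms at singular points
and stated covering theorems of the same kind as ours; see also \cite{KrM06}.
The behaviour of separation coordinates at singularities is among the topics
of the problem list \cite[Section~9.2]{BKM}. Finally, the symmetric metrics on
the projective spaces of nonconstant curvature admit no orthogonal separation
\cite{GM,BDMN}.

Theorem~\ref{thm:tangent} describes the leading terms of a St\"ackel system at
an arbitrary point. Theorem~\ref{thm:local} shows that they determine the
coordinate web up to a local diffeomorphism and form a complete invariant of
it. Thus curvature produces no new singularities. Theorem~\ref{thm:global} is
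the global counterpart: on the universal cover of a closed manifold, the web
is diffeomorphic to a product of Kalnins--Miller webs and a Cartesian web.
Theorem~\ref{thm:analytic} derives the topological conclusion from separation
near one point of an analytic metric. It implies, for instance, that \emph{no}
analytic Riemannian metric on $\mathbb CP^m$, $m\ge2$, or on an exotic sphere,
separates orthogonally in any open set.

Two ideas in the proofs have clear predecessors. Branched coverings by flat
spaces appear in \cite{Kol,Kiy}, and splitting along groups of eigenvalues is
standard for geodesically equivalent metrics \cite{Mat}. Indefinite metrics
and nonorthogonal separation are not considered here.

\section{Preliminaries and Main results}

Throughout, $(M^n,g)$ is a connected $C^\infty$ Riemannian manifold and
$H=g^{-1}(p,p)$. A function $F=F^{ij}(x)p_ip_j$ on $T^*M$ is also regarded as
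a tensor field and, by means of $g$, as a field of self-adjoint operators. It
is a \emph{quadratic integral} if $\{H,F\}=0$. Quadratic integrals correspond
to the parallel sections of a linear connection, which is analytic if $g$ is,
and each of them is determined by its $2$-jet at one point; see
\cite{KrM16}.

\subsection{St\"ackel systems and their webs}

\begin{Definition}
A \emph{St\"ackel system} is an $n$-dimensional vector space $\F\ni H$ of
Poisson commuting quadratic integrals whose operators commute at every point.
The joint eigenspaces of $\F$ in $T_PM$ are its \emph{blocks} at $P$. The point
$P$ is \emph{regular} if all blocks are lines, and \emph{singular} otherwise.
The $n$ lines at the regular points form the \emph{web} of $\F$. The singular
set is denoted by $\Delta$.
\end{Definition}

The following statement is essentially known \cite{Kiy,AM}.

\begin{Proposition}\label{prop:basic}
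\textup{(a)} A space of quadratic integrals whose operators commute has
dimension at most $n$. Hence a quadratic integral on a connected open set whose
operator commutes with those of a St\"ackel system $\F$ is the restriction of
an element of $\F$.

\textup{(b)} The regular points of $\F$ form an open dense set. A point $P$ is
regular if and only if no nonzero element of $\F$ vanishes at $P$, and if and
only if $\F$ is diagonal in a smooth frame near $P$.
\end{Proposition}

By (b), if the webs of two St\"ackel systems, possibly of different metrics,
agree on a dense set, then their singular sets coincide and the webs agree at
all regular points.

We use the classical St\"ackel--Eisenhart theorem in the following form
\cite{Eis}, \cite[Proposition~1.1.3]{Kiy}, \cite{AM}. Near a regular point
there are coordinates $x_1,\dots,x_n$, whose coordinate lines form the web,
such that the element of $\F$ with value $p_i^2$ at the point $x$ depends on
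$x_i$ only. Denoting this element by $\varphi_i(x_i)\in\F$, we have
\begin{equation}\label{eq:stackel}
F=\sum_{i=1}^nF^{ii}(x)\,\varphi_i(x_i)\qquad\text{for all }F\in\F
\text{ and all }x.
\end{equation}
These coordinates separate the Hamilton--Jacobi equation. Conversely, every
system of orthogonal separation coordinates arises in this way from a local
St\"ackel system. By (b), $\Delta$ is the set to which the coordinate web does
not extend regularly; compare \cite[Proposition~1]{Akpan}.

\subsection{The web near a singular point}

Let $\G$ be a St\"ackel system on the unit sphere $S^k\subset\R^{k+1}$; for
$k=0$ put $\G=0$. These systems are listed in \cite{KM}, and their moduli space
is described in \cite{SV}. Every quadratic integral on a connected open subset
of $S^k$ is a quadratic form in the angular momenta $y_ap_b-y_bp_a$ \cite{Th}.
We therefore regard $\G$ as a space of integrals on $\R^{k+1}$. It contains
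\[
\Omega=|y|^2|p_y|^2-\langle y,p_y\rangle^2 .
\]
We define three \emph{models}, each a St\"ackel system on a Euclidean space.

\begin{itemize}
\item[(L)] The \emph{line}: $\R p^2$ on $\R$.
\item[(C)] The \emph{conical} model: $\R|p|^2\oplus\G$ on $\R^{k+1}$,
$k\ge1$. Writing $y=r\theta$, $\theta\in S^k$, its separation coordinates are
$r$ and those of $\G$.
\item[(P)] The \emph{parabolic} model: $\R|p|^2\oplus\R K\oplus\G$ on
$\R\times\R^{k+1}\ni(z,y)$, $k\ge0$, where
\[
K=z|p_y|^2-p_z\langle y,p_y\rangle .
\]
Writing $z=v^2-u^2$, $y=2uv\theta$, its separation coordinates are $u$, $v$
and those of $\G$.
\end{itemize}
We call the coordinate in (L) \emph{free}, the coordinates $r,u,v$
\emph{radial}, and the coordinates of $\G$ \emph{angular}. A \emph{product} of
systems is their direct sum on the Riemannian product.

\begin{Definition}
The \emph{tangent system} $\F^0$ of $\F$ at $P$ is the span of the lowest-order
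Taylor terms at $P$, with respect to $x$, of the elements of $\F$. It is a
space of quadratic functions on $T^*(T_PM)$.
\end{Definition}

\begin{Theorem}\label{thm:tangent}
At every point, $\F^0$ is a St\"ackel system on the Euclidean space $T_PM$. It
is a product of models \textup{(L)}, \textup{(C)}, \textup{(P)}, one for each
block.
\end{Theorem}

We call these models the \emph{factors} at $P$.

\begin{Theorem}\label{thm:local}
For every $P\in M$ there is a local diffeomorphism $(M,P)\to(T_PM,0)$, tangent
to the identity, which takes the web of $\F$ to the web of $\F^0$. It is
analytic if $g$ is analytic. Two germs of webs of St\"ackel systems are
diffeomorphic if and only if their tangent systems are isometric.
\end{Theorem}

For $n=2$ we recover the polar centre and the focus. The singularities for
$n=3$ are given in Table~\ref{tab:three}. Kiyohara's proper systems are those
with no factor having $k\ge1$.

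\begin{table}[ht]
\centering
\caption{All Riemannian singularities in dimension three.}
\label{tab:three}
\smallskip
\begin{tabular}{l|l|l}
\textbf{Tangent system}&\textbf{Coordinates}&\textbf{Singular set}\\ \hline
(C)$\times$(L), $k=1$&circular cylindrical&a line\\
(P)$\times$(L), $k=0$&parabolic cylindrical&a line\\
(P), $k=1$&rotational parabolic&a line\\
(C), $k=2$, $\G$ polar&spherical&a line\\
(C), $k=2$, $\G$ elliptic&sphero-conical (one modulus)&two crossing lines
\end{tabular}
\end{table}

\subsection{Closed manifolds}

\begin{Theorem}\label{thm:global}
Let $\F$ be a St\"ackel system on a closed Riemannian manifold $M$. Then there
is a diffeomorphism of the universal cover
\[
\widetilde M\longrightarrow S^{n_1}\times\dots\times S^{n_q}\times\R^d,
\qquad n_1,\dots,n_q\ge2,\quad q,d\ge0,
\]
which takes the web of $\F$ to the product of the webs of St\"ackel systems on
the round spheres and the Cartesian web of $\R^d$. Under this diffeomorphism a
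subgroup of finite index in $\pi_1(M)$ acts by isometries of the standard
metric. A finite cover of $M$ is diffeomorphic to
$S^{n_1}\times\dots\times S^{n_q}\times(S^1)^d$.
\end{Theorem}

Conversely, every product of round spheres and circles has a St\"ackel system.

\begin{Theorem}\label{thm:analytic}
Let $(M,g)$ be a closed simply connected real-analytic Riemannian manifold. If
its geodesic flow admits orthogonal separation of variables near one point,
then $M$ is diffeomorphic to a product of spheres.
\end{Theorem}

Closed hyperbolic manifolds show that an assumption on $\pi_1(M)$ is needed.
Analyticity is needed because every manifold has a smooth metric that is flat
near a point.

\section{Proofs}

\subsection{Proof of Proposition \ref{prop:basic}}

Suppose that, on a connected open set, $TM$ is an orthogonal sum of smooth
distributions $E_1,\dots,E_m$, and that an integral $F$ acts on $E_a$ as a
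scalar $\rho_a$. For a unit field $Y\in E_a$ and for $X\in E_b$, $b\ne a$, the
Killing equation gives
\[
Y(\rho_a)=0,\qquad X(\rho_a)=2(\rho_b-\rho_a)\,g(\nabla_YY,X).
\]
This is a closed homogeneous linear system. So if $F$ vanishes at one point of
the set, it vanishes identically. The joint eigenspaces of a commuting family
form such distributions near every point of an open dense set. The dimension of
the family is therefore at most $m\le n$, and $m=n$ for a St\"ackel system.
This proves (a) and the density in (b).

Near a regular point there is a smooth diagonalising frame. Given such a frame,
evaluation at $P$ is injective by the above. If evaluation at $P$ is injective,
there must be $n$ blocks at $P$. \qed

\medskip
We record two observations for later use.

\textbf{Restriction.} Let $M=N\times N'$ locally, with $TN$ and $TN'$ orthogonal
and $\F$-invariant. Then $F=F_N+F_{N'}$ has no mixed terms. Setting the momenta
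of $N'$ equal to zero, we see that the restrictions $F_N$ to a leaf
$N\times\{Q\}$ commute, both as functions and as operators. They are integrals
of the induced metric.

\textbf{Closed sets.} Call a set $A$ of indices \emph{closed} if all
$\varphi_j(x_j)$, $j\in A$, lie in a fixed subspace $\F_A$ of dimension $|A|$.
Formula \eqref{eq:stackel}, read in $\F_A$ and in $\F/\F_A$, then gives
\begin{equation}\label{eq:closed}
\begin{aligned}
&F=\textstyle\sum_{j\in A}F^{jj}(x_A)\,p_j^2&&\text{for }F\in\F_A,\\
&\partial_jF^{ii}=0&&\text{for }F\in\F,\ j\in A,\ i\notin A,
\end{aligned}
\end{equation}
where $x_A=(x_j)_{j\in A}$. An intersection of closed sets is closed.

\subsection{Proof of Theorem \ref{thm:tangent}}

Choose a basis $F_\alpha$ of $\F$ adapted to the filtration by the order of
vanishing at $P$, with orders $d_\alpha$. In coordinates centred at $P$, the
functions $\varepsilon^{-d_\alpha}F_\alpha(\varepsilon x,p)$ converge in
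$C^\infty_{\mathrm{loc}}$ to a basis of $\F^0$. Both commutation relations pass
to the limit, so $\F^0$ is a St\"ackel system. It is invariant under dilations.
Moreover, locally uniformly in the regular points $\xi$ of $\F^0$,
\begin{equation}\label{eq:blowup}
\text{the web of $\F$ at $\varepsilon\xi$ tends to the web of $\F^0$ at $\xi$
as }\varepsilon\to0.
\end{equation}

Every $F\in\F^0$ commutes with the constant elements of $\F^0$, so it is block
diagonal. For constant vectors $X,Y$ in different blocks, the Killing equation
gives $\partial_XF(Y,Y)=-2\partial_YF(X,Y)=0$. Thus each diagonal block of $F$
depends only on its own variables. It is an integral, and it lies in $\F^0$ by
Proposition~\ref{prop:basic}(a). So $\F^0$ is a product, and we may assume that
there is one block and that $n\ge2$.

Now $F(0,p)=\kappa(F)|p|^2$ for a linear form $\kappa$ on $\F^0$. Put $r=|x|$.
Conservation along rays gives $F(x,\dd r)=\kappa(F)$. In separation coordinates
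this means $(\partial_ir)^2=\kappa(\varphi_i(x_i))$. After passing to a smaller
coordinate box and reparametrising, we have $\partial_ir=1$ for $i$ in a
nonempty set $I$, and $\partial_jr=0$ for $j\notin I$.

The Euler field $E=r\operatorname{grad}r$ preserves the web. Hence
$E=\sum_{i\in I}e_i(x_i)\partial_i$, where $e_i=rg^{ii}$. Differentiating
$\sum e_i=E(r)=r$ gives $e_i'=1$. After a shift of the coordinates,
\[
e_i=x_i>0,\qquad r=\sum_{i\in I}x_i,\qquad g_{ii}=r/x_i\quad(i\in I).
\]
These $g_{ii}$ do not depend on the other coordinates, so the $I$-leaves are
totally geodesic, hence flat. With $x_i=u_i^2$ their metric is
\[
4|u|^2|\dd u|^2=\dd r^2+4r^2g_{S^{|I|-1}},
\]
which is flat only if $|I|\le2$. If $|I|=1$, then one coordinate is $r$ and the
others are coordinates on $S^{n-1}$.

Let $|I|=2$, and write $u,v$ for the two $u_i$. A leaf is a piece of a plane
with metric $|\dd\zeta|^2$, where $\zeta=(v+\mathrm iu)^2$ and $E\zeta=\zeta$.
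Therefore
\[
x=(v^2-u^2)\,w+2uv\,e,
\]
where the orthonormal vectors $w,e$ depend only on the $x_j$, $j\notin I$. We
claim that $w$ is constant. Fix these coordinates and an index $j\notin I$.
Then
\[
g_{jj}=|(v^2-u^2)\,\partial_jw+2uv\,\partial_je|^2
\]
is a quartic form in $u,v$. Choose a linear form $\ell$ on $\F^0$ with
$\ell(H)=0$ and $\ell(\varphi_l)=\delta_{jl}$ for $l\notin I$. Applying it to
\eqref{eq:stackel} with $F=H$, we obtain $4(u^2+v^2)/g_{jj}=U(u)+V(v)$. This
function is homogeneous of degree $-2$, so it equals
$\alpha u^{-2}+\beta v^{-2}$ with $(\alpha,\beta)\ne0$. We arrive at the
polynomial identity
\[
(\alpha v^2+\beta u^2)\,g_{jj}=4u^2v^2(u^2+v^2).
\]
Setting $u=0$ or $v=0$ gives $\partial_jw=0$. Thus $u,v$ are the radial
coordinates of (P), and the other coordinates are coordinates on the unit
sphere of $w^\perp$.

In both cases, the restriction of $\F^0$ to a leaf of the spherical coordinates
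is a local St\"ackel system on a round sphere, and so extends to a system $\G$
on that sphere. The model (C) or (P) built from $\G$ has the same web as $\F^0$
on an open set. By Proposition~\ref{prop:basic}(a), it equals $\F^0$. \qed

\subsection{Proof of Theorem \ref{thm:local}}

\begin{Lemma}\label{lem:exact}
If the $1$-jet of a quadratic integral $F$ vanishes at $P$, then in normal
coordinates at $P$ the integral equals its quadratic Taylor term $F^0$.
\end{Lemma}

\begin{proof}
Let $\sigma(x,x')=\frac12\operatorname{dist}(x,x')^2
=\frac12|x|^2-\langle x,x'\rangle+O(|x'|^2)$. Conservation along the geodesic
from $x$ to $x'$ gives $F(x,\dd_x\sigma)=F(x',\dd_{x'}\sigma)$. For $x'=s\eta$
this reads
\[
F\bigl(x,\,x-s\eta+O(s^2)\bigr)=s^2F^0(\eta,x)+O(s^3).
\]
The terms of order $s$ show that the covector $x$ is in the kernel of
$F(x,\cdot)$. The terms of order $s^2$ then give $F(x,\eta)=F^0(\eta,x)$, which
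is homogeneous of degree two in $x$.
\end{proof}

Near $P$, the spectral projections of a generic element of $\F$ extend the
blocks at $P$ to smooth $\F$-invariant distributions $D_1,\dots,D_m$. All their
sums are integrable on the regular set, hence everywhere. So locally
$M=N_1\times\dots\times N_m$ with $TN_b=D_b$. The restriction of $\F$ to the
leaf $N_b$ through $P$ has dimension at most $\dim N_b$, and its leading terms
include the $b$-th factor of $\F^0$. It is therefore a St\"ackel system whose
tangent system is this factor.

\begin{Lemma}\label{lem:small}
The set $\Delta$ is contained in countably many submanifolds of codimension
two.
\end{Lemma}

\begin{proof}
For $m<n$, divide the points with $m$ blocks into the set $\Delta_m'$ of those
with a parabolic factor and the set $\Delta_m''$ of the others. It suffices to
show that each of these sets lies, near any of its points $P$, in a submanifold
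of codimension two. At nearby points with $m$ blocks, the blocks are the $D_b$.
Let $F^\circ$ denote the trace-free part of $F|_{D_b}$.

If the factor $b$ at $P$ is parabolic, take $F$ with leading term $K$. Then
$F^\circ$ vanishes on $\Delta_m'$, and its differential at $P$ is injective on
$D_b$. If $P\in\Delta_m''$, take a conical factor $b$ and $F$ with leading term
$\Omega$. At nearby points of $\Delta_m''$ this factor is conical, so the
restriction of $F$ to the leaf is a multiple of $H$ up to second-order terms.
Hence the first derivatives of $F^\circ$ along $N_b$ vanish on $\Delta_m''$.
Their differential at $P$ is injective on $D_b$. In both cases
$\dim D_b\ge2$.
\end{proof}

Consequently, almost all fibres of a submersion with one-dimensional fibres
miss $\Delta$, and the regular part of a connected open set is connected.

\medskip
\textbf{One block.}
Let $\F^0$ be (C) or (P), and use normal coordinates. By
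Lemma~\ref{lem:exact}, $\G\subset\F$. The elements of $\G$ are tangent to the
$k$-spheres on which $|y|$, and $z$ if present, are constant. At a regular
point their values form a $k$-dimensional space of diagonal tensors. Hence
$\G$ is spanned by the $\varphi_j$ for a set $J$ of $k$ indices. This set is
closed, and its lines are the angular lines of $\F^0$.

In particular $\partial_j|x|=0$ for $j\in J$. Since the rays are the gradient
lines of $|x|$, each $x_j$, $j\in J$, is constant along rays. So the direction
of $\dd x_j$ is constant along every ray that misses $\Delta$. By
\eqref{eq:blowup}, along almost every ray it is the same as for $\F^0$. The
remaining lines of the web thus span the tangent spaces of the sets
$\theta=\mathrm{const}$. This settles the case (C).

In the case (P), consider a plane $\Pi=\{(z,t\theta)\}$ with $\theta$ fixed; for
$k=0$ it is the whole neighbourhood. Restrict to $\Pi$ the metric and an element
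of $\F$ with leading term $K$. We obtain a surface with a quadratic integral.
If $k\ge1$, then by \eqref{eq:closed} the restrictions to the half-planes,
written in the coordinates $(z,|y|)$, do not depend on $\theta$. In particular,
both are invariant under $t\mapsto-t$.

We now use the classical two-dimensional argument \cite{Kol,BMF}. In an
isothermal coordinate $w$ tangent to $z+\mathrm it$, the coefficient $a(w)$ of
$p_w^2$ in the integral is holomorphic, and $a=-w+O(w^2)$. The function
\[
\zeta=\Bigl(\frac12\int_0^w\frac{\dd w}{\sqrt{-a(w)}}\Bigr)^2=w+O(w^2)
\]
is the unique holomorphic coordinate centred at $P$ in which this coefficient
is $-\zeta$. The eigendirections depend only on this coefficient and on the
conformal class. In the coordinate $\zeta$ they are therefore those of the
planar model (P). This settles $k=0$. For $k\ge1$, uniqueness shows that
$t\mapsto-t$ acts as $\zeta\mapsto\bar\zeta$. By Whitney's theorem on even
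functions \cite{Wh}, $\zeta=Z(z,t^2)+\mathrm it\,Y(z,t^2)$ with $Z,Y$ smooth
and real. The required diffeomorphism is
\[
(z,y)\longmapsto\bigl(Z(z,|y|^2),\ Y(z,|y|^2)\,y\bigr).
\]

\textbf{Several blocks.}
Use a coordinate box in $N_1\times\dots\times N_m$. On the regular set, the
lines of the web contained in $D_b$ are locally independent of the coordinates
of the other factors. Join two points with the same projection to $N_b$ by a
broken line, changing the other coordinates one at a time. For almost all pairs
this line misses $\Delta$. The $D_b$-parts of all elements of $\F$ at the two
points are then diagonal in one basis. This condition is closed, because one of
these forms is positive definite. It therefore holds for all pairs. Thus the
web is the product of the webs on the leaves through $P$, to which the previous
case applies. All the constructions are analytic if $g$ is.

\medskip
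\textbf{Uniqueness.}
If a diffeomorphism identifies two germs of webs, then by \eqref{eq:blowup} its
differential identifies the webs of the tangent systems. The pull-back of the
second Euclidean Hamiltonian is constant and diagonal in the first web. By
Proposition~\ref{prop:basic}(a) it belongs to the first tangent system, so it
is scalar on each block. Dilations of the individual factors preserve the web.
Composing with them, we obtain an isometry that identifies the webs, and hence
the tangent systems. The converse follows from the existence part. \qed

\medskip
The last argument also shows that the factors, and the division of the lines
into free, radial and angular ones, depend only on the web.

\subsection{Proof of Theorem \ref{thm:global}}

We shall construct, on a finite cover of $M$, a metric that has the same web
and is locally a product of unit spheres and lines. The construction takes five
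steps.

Near any point the lines of the web can be numbered continuously on the regular
set. This follows from Theorem~\ref{thm:local} by induction on $n$: the radial
lines of a model are distinguished, and local numberings on $S^k$ extend
globally because $k\le1$ or $S^k$ is simply connected. The germs of numberings
form a finite covering of $M$. We replace $M$ by a component of it, so that the
lines are numbered globally. A factor at $P$ is then also a set of indices. We
call it \emph{collapsing} if $k\ge1$, and \emph{focal} if it is parabolic with
$k=0$.

\subsubsection*{Step 1. The St\"ackel matrix near a singular point}

A \emph{model chart} is a chart given by Theorem~\ref{thm:local} whose domain is
a small box in the free and radial coordinates.

\begin{Lemma}\label{lem:G}
In a model chart at $P$, the space $\F_2$ of elements of $\F$ with zero $1$-jet
at $P$ is the direct sum of the spaces $\G$ of the factors.
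\end{Lemma}

\begin{proof}
The leading terms of $\F_2$ form this direct sum. By Lemma~\ref{lem:exact}, at
each point the images of the tensors of $\F_2$ lie in one subspace of dimension
at most $\dim\F_2$. So at a regular point $\F_2$ is spanned by the $\varphi_j$
for a set of indices. This set is constant, since the regular set is connected,
and it is the set of angular indices by \eqref{eq:blowup}. By
\eqref{eq:closed}, the tensors of $\F_2$ are invariant under the dilations of
the model chart. Hence they equal their leading terms.
\end{proof}

Let $s$ be a free or radial coordinate in a model chart. The regular part of
each level of $s$ is connected. So there is a well-defined element
$\psi_s(s)\in\F$ whose value at the regular points of this level is $p_s^2$.
For a free coordinate, $\psi_s$ is smooth and nonzero.

\begin{Lemma}\label{lem:psi}
Let $s$ be a radial coordinate of a factor with sphere system $\G$.
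\begin{itemize}
\item[\textup{(a)}] If $k\ge1$, then $s^2\psi_s(s)\to-\Omega$ as $s\to0$.
\item[\textup{(b)}] Modulo $\G$, the function $\psi_s$ extends to a smooth even
function that is nonzero at $s=0$.
\item[\textup{(c)}] In a parabolic factor there is a smooth curve $\gamma$ in
$\F/\G$, with $\gamma(0)$ and $\gamma'(0)$ linearly independent, such that
$\psi_u(u)\equiv-\gamma(-u^2)$ and $\psi_v(v)\equiv\gamma(v^2)$ for small
$u,v$. At some regular point, the coefficients of $p_u^2$ and $p_v^2$ in
$\gamma'(0)$ are both nonzero.
\end{itemize}
\end{Lemma}

\begin{proof}
Fix a regular point $Q$ of the product of the other factors, with separation
coordinates $x_l$. Fix a regular point $\theta$ of $\G$, and let $q_j$ be the
components of $p_y$ along the orthonormal frame of the web of $\G$ at $\theta$.
There are elements $G_j\in\G$ with value $t^2q_j^2$ at $y=t\theta$, and
$\sum G_j=\Omega$.

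In the conical case, on the line $y=t\theta$ we have
$H=a(t)p_t^2+\sum b_j(t)q_j^2+\sum h_l(t)p_l^2$, with coefficients smooth and
positive across $t=0$. Hence
\[
\psi_r(|t|)=\frac1{a(t)}\Bigl(H-\sum h_l(t)\varphi_l-t^{-2}\sum b_j(t)G_j\Bigr).
\]
At $y=0$ the metric makes almost every $\theta$ orthogonal to its Euclidean
complement. It is thus a multiple of the Euclidean metric on the factor, and
$b_j(0)=a(0)$. This gives (a). It also gives (b), since at $y=0$ the element
$H-\sum h_l(0)\varphi_l$ is nonzero while $\G$ vanishes.

For a parabolic factor with $k\ge1$, the same argument applies to $u$ in the
chart $(u\theta,v)$, $v>0$, and symmetrically to $v$. For $k=0$, statement (b)
holds because $(u,v)$ and $(-u,-v)$ give the same point, which is regular
unless $u=v=0$.

For (c), work on the plane $y=t\theta$ and put $H_0=p_z^2+p_t^2$,
$K_0=zp_t^2-tp_zp_t$. Then
\[
p_u^2=4(K_0+u^2H_0),\qquad p_v^2=4(v^2H_0-K_0).
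\]
The planar part of $F\in\F$ is diagonal in $u,v$. So its Euclidean trace-free
part is pointwise proportional to that of $K_0$, whose components are, up to
constants, $z$ and $t$. By Hadamard's lemma the factor of proportionality is
smooth. Thus
\[
F=\alpha H_0+\beta K_0+\sum b_jq_j^2+\sum f_lp_l^2
\]
with coefficients smooth in $(z,t)$. Evaluate $(\alpha,\beta,f_l)$ at $z=t=0$ on
$H$, on an element with leading term $K$, and on the $\varphi_l$. For $Q$ close
to the origin the results are linearly independent. Hence
$F\mapsto(\alpha,\beta,f_l)(z,t)$ is an isomorphism $\F/\G\to\R^{n-k}$ for small
$(z,t)$. Let $\hat H(z,t)$ and $\hat K(z,t)$ be the preimages of $(1,0,0)$ and
$(0,1,0)$. Then
\[
\psi_u\equiv4(\hat K+u^2\hat H),\qquad\psi_v\equiv4(v^2\hat H-\hat K).
\]
Restricting to the two halves of the axis $t=0$ gives the formulas in (c), with
$\gamma(z)=4(z\hat H-\hat K)(z,0)$. For $z>0$, the element
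$4\hat K(z,0)\equiv\psi_u(0)$ is constant. So $\gamma(0)=-4\hat K(0)$ and
$\gamma'(0)=4\hat H(0)$. These are independent, and the planar part of the
latter is positive definite near $z=t=0$.
\end{proof}

\subsubsection*{Step 2. Global separation coordinates}

Fix a Euclidean norm on $\F$, and normalise the separation coordinates by
$|\varphi_i|=1$. They are then unique up to $x_i\mapsto\pm x_i+\mathrm{const}$,
and $h=\sum\dd x_i^2$ is a flat metric on the regular set. In a model chart,
\begin{equation}\label{eq:dx}
\dd x_i=\pm|\psi_s(s)|^{1/2}\,\dd s .
\end{equation}
Let $M^\flat$ be the connected open set of points with no collapsing factor. In
a focal factor, suitably shifted coordinates $x_i,x_j$ are odd functions of
$u,v$ respectively, with nonzero derivatives. So $h$ makes $M^\flat$ a flat
orbifold, whose local groups are generated by the maps
$(x_i,x_j)\mapsto(-x_i,-x_j)$.

This orbifold is complete. Indeed, $g(\partial_i,\partial_i)$ is the operator
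norm of $\varphi_i(x_i)$ at $x$, so $g\le Ch$ by compactness. A curve of finite
$h$-length therefore has a limit in $M$. If the limit point had a collapsing
factor, a radial coordinate would tend to zero along the curve. By
\eqref{eq:dx} and Lemma~\ref{lem:psi}(a), the length would be infinite.

A complete connected flat orbifold is the quotient of $\R^n$ by a discrete
group of isometries \cite[\S13.3]{Rat}. We obtain a smooth map
\[
\Phi\colon\R^n\to\R^n/\Gamma=M^\flat,\qquad
\Gamma\subset\operatorname{Isom}(\R)^n,
\]
which takes the coordinate lines to the web. The preimage of $\Delta$ is a
locally finite union of subspaces $\{x_i=a,\ x_j=b\}$. The functions
$\varphi_i$ extend smoothly across it by Lemma~\ref{lem:psi}(b). Hence each is a
function $\varphi_i\colon\R\to\F$ of $x_i$ alone, invariant under the projection
$\Gamma_i$ of $\Gamma$ to the $i$-th factor. From now on, closed sets are
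understood globally.

\subsubsection*{Step 3. The collapsing spheres}

The set $J$ of angular indices of a collapsing factor, at some point, is called
a \emph{spherical set}. Let $\G\ni\Omega$ be its system; by Lemma~\ref{lem:G},
$\G\subset\F$. If $i$ is a radial index of this factor, then by
Lemma~\ref{lem:psi}(a) and \eqref{eq:dx}
\begin{equation}\label{eq:limit}
\varphi_i(x_i)\to-\Omega/|\Omega|\quad\text{as $x_i$ tends to one of }\pm\infty.
\end{equation}
We say that $i$ \emph{collapses} $J$ at this end.

\medskip
(i) \emph{The set $J$ is closed, with $\F_J=\G$. For each $F\in\G$ there is a
constant $C$ with $-C\Omega\le F\le C\Omega$ on $T^*M$, and $\Omega\ge0$. If
$|J|\ge2$, the metric $\sum_{j\in J}\dd x_j^2/\Omega^{jj}$ on the $J$-leaves has
curvature $1$.}

Let $\Phi(x)$ be a regular point of the model chart. Let $S$ be the
\emph{small sphere} through it, on which only the variable $\theta$ of our factor
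changes. It is compact, and it is cut out by functions that are constant in the
$J$-directions. So the set of points of $x+\R^J$ mapped into $S$ is open and
closed, and $\Phi(x+\R^J)\subset S$. At the regular points of $S$ we have
$\varphi_j\in\G$ for $j\in J$. Hence this holds for all values of $x_j$. By
\eqref{eq:closed}, the elements of $\G$ are given everywhere by the same
functions of $x_J$ as on $S$, where the other assertions are clear.

Every value of $\varphi_i$ equals $p_i^2$ at some regular point. Since
$\Omega\ge0$, the limit in \eqref{eq:limit} is never a value of $\varphi_i$.

\medskip
(ii) \emph{A closed set $A$ that contains a radial index of a factor contains
the whole factor.}

If $k\ge1$, then $\Omega\in\F_A$ by \eqref{eq:limit}. So $A$ contains the angular
indices and $\G\subset\F_A$. In the parabolic case $\F_A/\G$ then contains
$\gamma'(0)$, so $A$ contains both radial indices by Lemma~\ref{lem:psi}(c).

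\medskip
(iii) \emph{Let $i$ collapse $J$. Let $x^\nu$ be regular points such that
$x_i^\nu$ tends to the corresponding end and $\Phi(x^\nu)\to Q$. Then $J$ lies in
the angular set of a single factor at $Q$. Either $i$ is angular at $Q$, or it
is radial in a factor with angular set $J$.}

The element $\varphi_i(x_i^\nu)$ is nonnegative at $\Phi(x^\nu)$. So
\eqref{eq:limit} and $\Omega\ge0$ imply that $\Omega$ has zero $1$-jet at $Q$. By
Lemma~\ref{lem:G}, $\Omega$ is a sum of elements of the sphere systems at $Q$.
Two nonzero summands would make the $J$-leaves Riemannian products, contrary to
(i). If $i$ were free or focal at $Q$, the limit \eqref{eq:limit} would be a
value of $\varphi_i$. If $i$ is radial in a collapsing factor at $Q$, then by
Lemma~\ref{lem:psi}(a) the tensor $\Omega$ of that factor is proportional to
ours, so its angular set is $J$.

\medskip
Let $T$ be the set of indices that are nowhere angular. Let $\J$ be the family
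of spherical sets collapsed by indices of $T$.

\medskip
(iv) \emph{If a spherical set $J'$ meets $J\in\J$, then $J'\subset J$.}

Suppose that the closed set $A=J\cap J'$ differs from $J'$. Consider a small
sphere of $J'$ with its unit round metric. We claim that at some point of it a
factor meets both $A$ and $J'\setminus A$. Otherwise these two sets define
smooth, orthogonal, integrable distributions on the whole sphere. The second is
totally geodesic by \eqref{eq:closed}. Along a great circle tangent to it, the
symmetric shape operator $B$ of the $A$-leaves satisfies the Riccati equation
$B'=B^2+\Id$; see \cite{Fer}. Then $(\tr B)'\ge(\tr B)^2/|A|+|A|$, which is
impossible on the whole line.

By (ii), the radial indices of such a factor are not in $A$. So some
$i'\in J'\setminus J$ collapses a set $J''$ that meets $J$. Let $i\in T$ collapse
$J$; then $i\notin J'$. Send $x_i$ and $x_{i'}$ to their ends simultaneously,
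and let $Q$ be a limit point in $M$. By (iii), at $Q$ the index $i$ is radial
with angular set $J$, and $J''\subset J$. There are two cases.
\begin{itemize}
\item If $i'$ is radial at $Q$, its angular set is $J''$, so it lies in the same
factor as $i$. Then $i\in J'$ by (ii), a contradiction.
\item If $i'$ is angular at $Q$, it lies in a spherical set disjoint from $J$.
By (ii) this set contains $J''$, again a contradiction.
\end{itemize}

(v) \emph{The tensor $\Omega=\Omega_J$ depends only on $J$.}

Let $\Omega,\Omega'\in\F_J$ come from two model charts, and let $|J|\ge2$. By (i),
on a small sphere of the first chart both define metrics of curvature $1$, so
both are unit round metrics. Let $\kappa$ be the maximum or the minimum of
$\Omega'/\Omega$ on the nonzero covectors of this sphere. At an extremal covector
$\dd\Omega'=\kappa\,\dd\Omega$. This relation persists along the
$\Omega$-trajectory, since $\{\Omega,\Omega'\}=0$. The corresponding great circle
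is thus a simple closed geodesic of $\Omega'$ of length $2\pi/\sqrt\kappa$. Hence
$\kappa=1$ and $\Omega'=\Omega$.

If $J=\{j\}$, then $\Omega'$ is a positive multiple of $\Omega$. In the first
chart $x_j$ is $|\Omega|^{1/2}$ times the polar angle. So an open set of
$x_j$-lines first close up after length $2\pi|\Omega|^{1/2}$. This number is
therefore the length of the shortest translation along the $x_j$-axis in
$\Gamma$. The same holds for $\Omega'$, so $\Omega'=\Omega$.

\medskip
(vi) \emph{The family $\J$ is a partition of the complement of $T$. At each point
$P$, a set $J\in\J$ is either the angular set of a factor whose radial indices
lie in $T$, or a union of factors. In the latter case, $\Omega_J$ defines a
smooth metric on the product $N_J$ of these factors. This metric is locally
isometric to the unit sphere $S^{|J|}$ and has the St\"ackel system $\F_J$.}

The members of $\J$ are disjoint by (iv), and every maximal spherical set
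belongs to $\J$ by (ii). This gives the first assertion. Suppose that a factor
meets $J$ without being contained in it. By (ii), its radial indices lie
neither in $J$ nor in another member of $\J$, so they lie in $T$. Its angular set
then belongs to $\J$, and so equals $J$.

If $J$ is a union of factors, the elements of $\F_J$ are tensors on $N_J$ by
\eqref{eq:closed}. By a dimension count, their leading terms span the product of
these factors of $\F^0$. So some $F\in\F_J$ is positive definite on $N_J$ at $P$.
By (i), the same is true of $\Omega_J$, and the remaining assertions follow.

\subsubsection*{Step 4. The radial coordinates form chains}

Call $i\in T$ \emph{active} if it is radial somewhere. If $i$ collapses a set,
then $\Gamma_i$ contains no nontrivial translation, because the limit
\eqref{eq:limit} is not attained. If $i$ lies in a focal factor, then $\Gamma_i$
contains a reflection, and it is discrete because $\varphi_i$ is nonconstant by
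Lemma~\ref{lem:psi}(c). So for active $i$ the quotient $\R/\Gamma_i$ is a line,
a half-line or a segment. Adding its infinite ends, we obtain a compact interval
$B_i$.

In a model chart, the class of $x_i$ in $B_i$ is a function of the corresponding
coordinate $s$ alone. It therefore extends to a continuous map
$b_i\colon M\to B_i$. The value $b_i(P)$ is an infinite end exactly when $i$ lies
in a collapsing factor at $P$. The map $(b_i)\colon M\to\prod B_i$ has compact
dense image, so it is \emph{surjective}.

We give each end a \emph{label}. At an infinite end, $i$ collapses a set
$J\in\J$, determined by \eqref{eq:limit}; the label is $J$. The label of a finite
end $a$ is the pair $\pm\varphi_i(a)$. For a label $e$, put $\G_e=\F_J$ in the
first case and $\G_e=0$ in the second.

\medskip
(vii) \emph{Distinct active indices $i,j$ are the radial indices of one
parabolic factor at $P$ if and only if $b_i(P)$ and $b_j(P)$ are ends with the
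same label.}

This is clear for collapsing factors and infinite ends. In a focal factor,
$b_i(P)$ and $b_j(P)$ are finite ends, and $\varphi_i=-\varphi_j$ there by
Lemma~\ref{lem:psi}(c). Conversely, suppose that these values are finite and
that $i,j$ lie in different factors. Then the same pair of values is taken at a
regular point near $P$, where $\varphi_i$ and $\varphi_j$ are independent.

\medskip
By (vii) and surjectivity, a label is carried by at most two indices. We call
it a \emph{link} if it is carried by two. Consider the graph whose vertices are
the active indices and whose edges are the links. Each vertex has degree at most
two.

An \emph{admissible parameter} at an infinite end is the radial coordinate $s$
of a model chart at a point over this end. At a finite end $a$ it is $|x_i-a|$.
We also allow composition with odd local diffeomorphisms preserving the sign; in
particular, $|u|$ and $|v|$ are admissible in a focal factor. Any two admissible
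parameters at one end differ by such a diffeomorphism. Indeed, by
Lemma~\ref{lem:psi}(b), the ray of $\psi_s(0)$ in $\F/\G_e$ depends only on the
end. For a linear form $\ell$ positive on this ray, the integral
$\int_0^s\ell(\psi_s)^{1/2}\dd s$ is independent of the parameter, and it is an
odd local diffeomorphism of $s$.

\medskip
(viii) \emph{The graph has no cycles.}

Let $i_1,\dots,i_m$, $m\ge2$, be a cycle, with distinct links $e_a$ joining
$i_a$ to $i_{a+1}$, $a\in\mathbb Z/m$. Fix generic values of all other
coordinates $x_l$, and let $W$ be the span of the $\varphi_l(x_l)$. It has
codimension $m$, contains every $\G_{e_a}$, and does not contain $H$. Let $s_a$
be an admissible parameter at the $e_a$-end of $B_{i_a}$, and put
$K_a=\psi_{s_a}(0)\in\F/W$. At regular points,
\[
F\equiv\sum_aF(\dd s_a)\,\psi_{s_a}(s_a)\pmod W .
\]
Let all $s_a$ tend to zero along a sequence that converges in $M$. By (vii), at
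the limit point each $i_a$ lies in a line factor or a conical factor. So the
covectors $\dd s_a$ stay bounded. Passing to the limit, we see that the $K_a$
span $\F/W$, hence form a basis, and that $H$ has nonnegative coordinates in
this basis.

Now send each $i_a$ to its other end. By (vii), surjectivity and
Lemma~\ref{lem:psi}(c), the limit vectors are positive multiples of $-K_{a-1}$.
So $H$ also has nonpositive coordinates. Thus $H\in W$, a contradiction.

\medskip
(ix) \emph{Let $e$ be a link joining $i$ and $j$. Near the $e$-ends of $B_i$ and
$B_j$ there is a function $\mu$ with the following property. In every parabolic
factor with radial coordinates $u$ for $i$ and $v$ for $j$,}
\[
\mu\circ b_i=f(-u^2),\qquad\mu\circ b_j=f(v^2),
\]
\emph{where $f$ is smooth, $f(0)=0$ and $f'(0)>0$.}

Take one such factor, and linear forms $\ell_0,\ell_1$ on $\F/\G_e$ dual to
$\gamma(0),\gamma'(0)$. Put $\mu=\ell_1(\varphi_i)/\ell_0(\varphi_i)$ on $B_i$
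and $\mu=\ell_1(\varphi_j)/\ell_0(\varphi_j)$ on $B_j$. In any such factor,
$f=\ell_1(\gamma)/\ell_0(\gamma)$. The conditions $\ell_0(\gamma(0))\ne0$,
$f(0)=0$ and $f'(0)>0$ can be read off at either of the two ends alone, in any
admissible parameter. They hold for the chosen factor. Every pair consisting of
an $e$-end of $B_i$ and an $e$-end of $B_j$ occurs in some parabolic factor, so
they hold at all $e$-ends.

\subsubsection*{Step 5. The standard metric}

By (viii), each component of the graph is a path $i_1,\dots,i_m$, $m\ge1$. Call
the integers $0,\dots,m$ its \emph{nodes}. Choose continuous surjections
$\lambda_a\colon B_{i_a}\to[a-1,a]$, smooth in the interior, as follows.
\begin{itemize}
\item If the two ends have different labels, $\lambda_a$ is monotone with no
interior critical point.
\item If they have the same label, which forces $a\in\{1,m\}$, both ends go to
one node. There is exactly one interior critical point, the \emph{fold}, and it
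goes to the other node.
\item Near the ends labelled by the link between $i_c$ and $i_{c+1}$, the
functions $\lambda_c$ and $\lambda_{c+1}$ equal $c+\mu$, with $\mu$ as in (ix).
\item Near any other end, and near a fold, $\lambda_a=c\pm s^2$ for a node $c$.
Here $s$ is admissible at an end, and $s=x_{i_a}-\mathrm{const}$ at a fold.
\end{itemize}
We regard the $\lambda_a$ as functions on $M$. Each $J\in\J$ corresponds to
exactly one node $c$ of one path. For this node put $V_c=\R^{|J|+1}$ and
$g_c=\sum_{j\in J}\dd x_j^2/\Omega_J^{jj}$. For the other nodes put $V_c=\R$ and
$g_c=0$. Define $\rho_0,\dots,\rho_m\ge0$ by the usual formula for elliptic
coordinates,
\begin{equation}\label{eq:chi}
\chi(\tau):=\prod_{a=1}^m(\lambda_a-\tau)
=\sum_{c=0}^m\rho_c^2\prod_{c'\ne c}(c'-\tau).
\end{equation}
Thus $\rho_c^2=\chi(c)/\prod_{c'\ne c}(c'-c)\ge0$ and $\sum\rho_c^2=1$. On an
open dense subset of $M$ put
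\[
g_*=\sum_{\text{paths}}\ \sum_{c=0}^m\bigl(\dd\rho_c^2+\rho_c^2\,g_c\bigr)
+\sum_{i\in T\text{ not active}}\dd x_i^2 .
\]
We show that $g_*$ extends to a smooth Riemannian metric near every point $P$.
Take a model chart at $P$ and fix a path. By (vii), its indices are distributed
among factors of three kinds.

\begin{enumerate}
\item The value $\lambda_a(P)$ is not a node. Then $i_a$ is free, and
$\lambda_a$ is a coordinate on its factor.

\item The value $\lambda_a(P)=c$ is a node taken by no other $\lambda_{a'}$ at
$P$. The factor is a line or is conical, and $\lambda_a=c\pm|Y_c|^2$ for a smooth
coordinate $Y_c\in V_c$ on it. In the conical case $Y_c=s\theta$, which is a
smooth coordinate because $s$ is an odd local diffeomorphism of $r$.

\item We have $\lambda_c(P)=\lambda_{c+1}(P)=c$. The factor is parabolic. Write
$f(t)=tf_1(t)$ in (ix), and put
\[
Z_c=f(v^2)+f(-u^2),\qquad
Y_c=\tfrac12\sqrt{f_1(v^2)f_1(-u^2)}\;y\in V_c .
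\]
The numbers $v^2$ and $-u^2$ are $\frac12\bigl(z\pm\sqrt{z^2+|y|^2}\bigr)$. By
\cite{Wh}, smooth symmetric functions of them are smooth in $(z,y)$. The linear
part of $(Z_c,Y_c)$ is $f'(0)(z,y/2)$, so these are coordinates on the factor.
Moreover,
\[
(\lambda_c-\tau)(\lambda_{c+1}-\tau)=(c-\tau)^2+(c-\tau)Z_c-|Y_c|^2 .
\]
\end{enumerate}

Accordingly, near $P$ the polynomial $\chi$ is a product of pairwise coprime
linear and quadratic polynomials with smooth coefficients. Suppose that the node
$c$ is attained at $P$. Then $\rho_c^2/|Y_c|^2$ is a constant multiple of the
product of the other polynomials at $\tau=c$, so it is smooth and positive. Put
$X_c=(\rho_c/|Y_c|)\,Y_c$. If $c$ is not attained, put $X_c=\rho_c\theta_c$. Here
$\theta_c=1$ if $V_c=\R$, and otherwise $\theta_c$ is a local isometry from $N_J$
to the unit sphere of $V_c$, given by (vi). Then $(X_0,\dots,X_m)$ is a smooth map
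to the unit sphere of $\bigoplus V_c$. This sphere has dimension at least two,
since a path with $m=1$ has an infinite end.

Taking all paths together with the inactive coordinates $x_i$, we obtain a smooth
map $\Psi$ from a neighbourhood of $P$ to the $n$-dimensional manifold
\[
\mathbb X=S^{n_1}\times\dots\times S^{n_q}\times\R^d .
\]
It has a smooth local left inverse. Indeed, the $X_c$ determine $\chi$ by
\eqref{eq:chi}, and the coprime factors of $\chi$ depend smoothly on $\chi$. They
give the $\lambda_a$ of case~1, the $Z_c$ and the ratios $\rho_c/|Y_c|$, and hence
the $Y_c$. The remaining variables are $\theta_c=X_c/|X_c|$. By (vi), these
functions and the inactive $x_i$ form a coordinate system near $P$. So $\Psi$ is a
local diffeomorphism. By (v) and (vi), it pulls the standard metric back to $g_*$.

The map $\Psi$ takes the web of $\F$ to a product web. On each sphere, this web
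is formed by the elliptic coordinates \eqref{eq:chi} of $(|X_0|,\dots,|X_m|)$ and
by the webs of St\"ackel systems on the unit spheres of the $V_c$. This is the
Kalnins--Miller composition, which is the web of a St\"ackel system of the round
sphere \cite{KM,SV}. Thus, near every point, the web of $\F$ is the web of a
local St\"ackel system of $g_*$. By Proposition~\ref{prop:basic}(a), these local
systems agree on overlaps, so they define one system on $\widetilde M$.

The metric $g_*$ is complete and locally isometric to the simply connected
symmetric space $\mathbb X$. Hence one of the maps $\Psi$ extends to an isometry
$(\widetilde M,g_*)\to\mathbb X$. It identifies our system with a product system
on an open set, and therefore everywhere. Since $g_*$ is defined on a finite cover
of the original manifold, a subgroup of finite index in its fundamental group
acts by isometries.

Finally, if a closed manifold of nonnegative sectional curvature has universal
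cover $N\times\R^d$ with $N$ compact, then it has a finite cover diffeomorphic to
$N\times(S^1)^d$ \cite[Theorem~9.2]{CG}. Applied to $g_*$, this gives the last
assertion. \qed

\subsection{Proof of Theorem \ref{thm:analytic}}

The separation gives a St\"ackel system on an open set. Its elements are local
parallel sections of an analytic linear connection. A parallel section defined
near a point of an analytic coordinate ball extends to the ball: transport it
along the segments issuing from that point, and apply the identity theorem to its
covariant derivative. This is the argument used for the disk in \cite{Akpan}. The
section can thus be continued along every path, and it extends to $M$ because $M$
is simply connected. Both commutation relations persist by analyticity. So $M$
carries a St\"ackel system, and Theorem~\ref{thm:global} applies with
$\widetilde M=M$ and $d=0$. \qed

\end{document}
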